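\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\deq}{\coloneqq}
\newcommand{\pin}{\mathsf{Pin}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\var}{var}
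\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Shift Harnack Inequalities for Random Surfaces:\\ Delocalization in Two Dimensions for Every Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that real-valued random surfaces on the square lattice have at least logarithmic variance for \emph{every} even potential $U$ that is bounded below and satisfies $0<\int e^{-U}<\infty$. The potential need only be measurable, and it may impose arbitrary hard constraints. This removes the regularity assumptions made from the work of Brascamp, Lieb and Lebowitz through that of Mi\l{}o\'s and Peled. The result holds on the torus and, provided that small gradients are not forbidden, at the center of a box with zero boundary values. The proof establishes a shift Harnack inequality for the height, with the logarithm of the length scale in the role of time. It also gives sharp small-ball and tail estimates, a logarithmic lower bound on the maximum, and power-law decay of correlations for $O(N)$ spin systems with measurable interactions.
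\end{abstract}

{\small
\setcounter{tocdepth}{2}
\tableofcontents}

\section{Introduction}\label{sec:intro}

A shift Harnack inequality says that a probability measure changes little when it is translated. Altschuler and Chewi~\cite{AC24} proved sharp inequalities of this kind for diffusions by \emph{composing shifts}: the translation is spread along an auxiliary process, each step pays a quadratic price for its share, and the prices are added. They also connected these inequalities to upper bounds on curvature and to sub-Gaussian concentration of the score.

In this paper we use these ideas to answer an old question of statistical mechanics: is a two-dimensional random surface rough no matter what its interaction is? We first describe the model.

\paragraph*{Random surfaces and delocalization.}
A \emph{potential} is an even Borel function $U:\R\to(-\infty,\infty]$ such that
\begin{align}\label{eq:admissible}
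    \inf U>-\infty \qquad\text{and}\qquad 0<\int e^{-U}<\infty\,.
\end{align}
These are the usual conditions for the model to be defined. Given a finite graph and a set $\pin$ of pinned vertices, the random surface $\varphi$ vanishes on $\pin$ and has law
\begin{align}\label{eq:model}
    \frac{1}{\cZ}\exp\Bigl(-\sum_{x\sim y}U(\varphi_x-\varphi_y)\Bigr)\prod_{x\notin\pin}\D\varphi_x\,,
\end{align}
where edges between two pinned vertices are omitted. We consider the two standard geometries.
\begin{itemize}
    \item \underline{Torus.} The graph is $(\Z/2n\Z)^2$, and $\pin$ is any single vertex other than the origin.
    \item \underline{Box.} The graph is $\Lambda_n\deq\{-n,\dots,n\}^2$, and $\pin=\Lambda_n\setminus\Lambda_{n-1}$. In this geometry we always assume in addition that
    \begin{align}\label{eq:box}
        \int_0^\delta e^{-U}>0\qquad\text{for all }\delta>0\,.
    \end{align}
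\end{itemize}
Some condition like~\eqref{eq:box} is needed for zero boundary values to make sense.\footnote{If $U(s)$ is finite only for $2\le\abs s\le 3$, then two adjacent vertices next to the boundary differ by at most $1$ or by at least $4$, so $\cZ=0$.} In both geometries, $R$ denotes the $\ell^\infty$ distance from the origin to $\pin$.

For quadratic $U$, the surface is the lattice Gaussian free field and $\var\varphi_0\asymp\log R$. It has long been expected that this divergence, called \emph{delocalization}, does not depend on the details of the potential; see~\cite{BLL75,Vel06,MiP15,MaP22}. The known proofs are variants of the Mermin--Wagner argument~\cite{MW66,Mer67}. One adds a slowly varying function to the surface and expands the energy to second order, which requires regularity of $U$.

Brascamp, Lieb and Lebowitz~\cite{BLL75} treated smooth potentials under conditions on their derivatives; see also~\cite{DS80,FP81}. Ioffe, Shlosman and Velenik~\cite{ISV02} allowed uniformly small perturbations of potentials whose second derivative is bounded above. Mi\l{}o\'s and Peled~\cite{MiP15}, building on Richthammer~\cite{Ric07}, treated on the torus all potentials that are $C^2$ on an interval and infinite outside it. This includes the hammock potential, which is $0$ on $[-1,1]$ and $\infty$ elsewhere. For monotone potentials, Cohen-Alloro and Peled~\cite{CAP20} extended a key estimate of that proof to general graphs. To our knowledge, these results leave open even the potential that is $0$ for $1\le\abs s\le2$ and $\infty$ otherwise, let alone one whose allowed gradients form a Cantor set of positive measure.

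We show that no regularity is needed.

\begin{restatable}[Delocalization]{theorem}{delocthm}\label{thm:deloc}
Let $U$ be any potential and let $\eta\in(0,1)$. There are $c,C>0$, depending only on $U$ and $\eta$, such that the following hold on the torus and in the box. If $R\ge C$, then:
\begin{enumerate}[leftmargin=6.5em]
    \item[$(\mathsf{Var})$] $\var\varphi_0\ge c\log R$, where the variance may be infinite.
    \item[$(\mathsf{SmallBall})$] $\Pb\{\varphi_0\in J\}\le C\,\abs J/\sqrt{\log R}$ for every interval $J$ of length $\abs J\ge1/R$.
    \item[$(\mathsf{Tail})$] $\Pb\{\varphi_0\ge t\sqrt{\log R}\}\ge c\exp(-Ct^2)$ for all $0\le t\le R^{1-\eta}$.
\end{enumerate}
If $n\ge C$, then:
\begin{enumerate}[leftmargin=6.5em]
    \item[$(\mathsf{Max})$] $\Pb\{\max_x\abs{\varphi_x}\ge c\log n\}\ge1-n^{-c}$.
\end{enumerate}
\end{restatable}

The Gaussian free field shows that these orders of magnitude cannot be improved, and the hammock potential shows that the range of $t$ cannot extend to $R$; see \S\ref{app:tight}. The theorem is also stronger than~\cite{MiP15} for the potentials considered there. That work concerns the torus, requires $R\gtrsim\log^2n$, has the power $2/3$ of $\abs J/\sqrt{\log R}$ in the small-ball estimate, allows $t$ up to about $\sqrt R$, and bounds the maximum with probability $1/2$.

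\paragraph*{Relationship with shift Harnack inequalities.}
Behind Theorem~\ref{thm:deloc} is an inequality of the type introduced by F.-Y.\ Wang~\cite{Wan14}. Up to very small errors, the height can be translated as cheaply as a Gaussian variable with variance of order $\log R$.

\begin{restatable}[Shift Harnack inequality]{theorem}{harnackthm}\label{thm:harnack}
Let $U$ be any potential and let $\eta\in(0,1)$. There is $C=C(U,\eta)$ such that, in either geometry, if $R\ge C$ then there is a measure $\mu\le\law(\varphi_0)$ of mass at least $1-e^{-\sqrt R}$ satisfying
\begin{align*}
    {\mu(f(\cdot+t))}^p\le\exp\Bigl(3\,(p-1)+\frac{Cp\,t^2}{(p-1)\log R}\Bigr)\,\bigl\{\mu(f)+\exp(-R^{2-\eta})\bigr\}
\end{align*}
for all $p>1$, all $t\in\R$, and all Borel $f:\R\to[0,1]$.
\end{restatable}

Following the scheme of~\cite{AC24}, we divide the shift among $m\asymp\log R$ concentric annuli, so that the total price is $m\,(t/m)^2$. Three things stand in the way.

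First, the energy has no curvature to bound. We integrate out the odd vertices, which replaces the four edge weights around each of them by a \emph{continuous} function of its neighbors. This function is a smooth function plus a small remainder, and we route the shift around the vertices that use the remainder.

Second, the remainder matters wherever the continuous weight is small. We show by reflection that such vertices are sparse. At length scale $r$ our estimate loses a factor $e^{O(r)}$. This loss is affordable, and allowing it is what lets us treat the box.

Third, under hard constraints a fixed shift of the whole surface typically has infinite R\'enyi divergence. We therefore compose \emph{infinitesimal} shifts. A random upper bound on the curvature gives sub-Gaussian moments for the score, and these integrate to a shift Harnack inequality. In~\cite{AC24}, concentration of the score is deduced from the differential form of the shift Harnack inequality; we use that relationship in the opposite direction.

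\paragraph*{Implications for spin systems.}
Replace the heights by spins in the sphere $\mathbb S^{N-1}$, $N\ge2$, and replace $\varphi_x-\varphi_y$ in~\eqref{eq:model} by the geodesic distance $\dist(\varphi_x,\varphi_y)$. Pin the spins on $\pin$ to $e_1$. A potential now means a Borel function $U:[0,\pi]\to(-\infty,\infty]$ satisfying~\eqref{eq:admissible}. Power-law decay of correlations was proved for the usual $O(N)$ model in~\cite{MS77} and for continuous interactions in~\cite{ISV02}; see also~\cite{GV14,PS19}. We obtain it for all potentials.

\begin{restatable}[Decay of correlations]{theorem}{spinthm}\label{thm:spin}
For every $N\ge2$ and every potential $U$, there are $c,C>0$ such that, in either geometry, the spin system satisfies $\abs{\E\langle\varphi_0,e_1\rangle}\le R^{-c}$ whenever $R\ge C$.
\end{restatable}

In the box, the left side is the magnetization. On the torus with $\pin=\{z\}$, it is the absolute value of the two-point function $\E\langle\varphi_0,\varphi_z\rangle$ of the unpinned model.

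\paragraph*{Provenance of the techniques.}
The proofs are self-contained, but several ingredients come from earlier work. Slowly varying shifts are the classical spin waves~\cite{DS80,FP81}, and the second-moment case of our score estimate is the integration by parts behind Mermin's inequality~\cite{Mer67}. The extension to higher moments is a standard device in Stein's method~\cite{Cha07}. Splitting a continuous interaction into a smooth part and a sparse percolating part is the idea of~\cite{ISV02}. Cotar and Deuschel~\cite{CD12} integrated out one sublattice in order to gain convexity. Reflection positivity~\cite{FILS78} was used in~\cite{MiP15} to control exceptional edges. Its use for comparing flat and free boundary conditions is modeled on an argument of Chandgotia and Meyerovitch~\cite{CM21} for graph homomorphisms.

\paragraph*{Organization.}
In \S\ref{sec:prelim} we record facts about partition functions and define the star weight. In \S\ref{sec:reflect} we show that small star weights are sparse. In \S\ref{sec:shift} we construct the shifts and bound their scores. The three theorems are proved in \S\ref{sec:harnack}.

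\paragraph*{Setting.}
We treat heights and spins together. Let $\cX$ be $\R$ or $\mathbb S^{N-1}$, with base point $o=0$ or $e_1$, invariant measure $\D s$, and closed balls $B(s,\delta)$. Let $g_t$ be translation by $t$, or rotation by the angle $t$ in the $(e_1,e_2)$-plane. Put $\rho(s,s')\deq\exp(-U(\dist(s,s')))$. Multiplying $\rho$ and $\D s$ by constants does not change the model, so we assume
\begin{align}\label{eq:normal}
    0\le\rho\le1\,,\qquad \int\rho(s,s')\,\D s'=1\,.
\end{align}
The measure of $B\subseteq\cX$ is written $\abs B$. A vertex is even or odd according to the sum of its coordinates. Torus coordinates are taken in $\{-n+1,\dots,n\}$, and $n\ge4$. The constants $c,C$ may change from line to line and depend only on $U$, $\cX$ and $\eta$. Those in \S\ref{sec:prelim} and \S\ref{sec:reflect} do not depend on $\eta$.

\section{Preliminaries}\label{sec:prelim}

This section covers free partition functions (\S\ref{ssec:partition}), transfer operators (\S\ref{ssec:transfer}), and the star weight (\S\ref{ssec:star}).

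\subsection{Partition functions}\label{ssec:partition}

For a finite connected graph $\Gamma$, let $\nu_\Gamma(\D\varphi)\deq\prod_{x\sim y}\rho(\varphi_x,\varphi_y)\prod_x\D\varphi_x$, with no vertex pinned. By invariance, every one-site marginal of $\nu_\Gamma$ equals $Z(\Gamma)\,\D s$. Here $Z(\Gamma)$ is the partition function with one vertex pinned, and it depends neither on that vertex nor on its value.

\begin{lemma}[Cutting]\label{lem:cut}
We have $Z(\Gamma)\le1$. If $\Gamma_1,\dots,\Gamma_k$ are vertex-disjoint connected subgraphs of $\Gamma$, then $Z(\Gamma)\le\prod_iZ(\Gamma_i)$. The same holds if some edges carry a smaller non-negative weight that depends only on distance.
\end{lemma}
\begin{proof}
Since $\rho\le1$, deleting an edge can only increase the integral. Delete edges until the $\Gamma_i$ and the remaining vertices are joined in a tree. By~\eqref{eq:normal}, partition functions multiply across a bridge, and a single vertex contributes $1$.
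\end{proof}

Let $Z(a,b)$ be the partition function of the rectangle $\{0,\dots,a\}\times\{0,\dots,b\}$, and set
\begin{align*}
    \lambda\deq\sup_{a,b\ge1}Z(a,b)^{1/(ab)}\,.
\end{align*}

\begin{lemma}\label{lem:free}
We have $0<\lambda\le1$, and $\lambda^{(a+1)(b+1)}\le Z(a,b)\le\lambda^{ab}$ for all $a,b\ge0$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:cut} gives $\lambda\le1$. Also $Z(1,1)>0$, since it is the integral of the square of the probability density $s\mapsto\int\rho(o,y)\,\rho(y,s)\,\D y$. The upper bound holds by definition, together with $Z(a,0)=Z(0,b)=1$.

The edge weights of a single column with one pinned vertex define a probability measure. Jensen's inequality on the middle column therefore gives $Z(2a,b)\ge Z(a,b)^2$, and likewise $Z(a,2b)\ge Z(a,b)^2$. For $a_0,b_0\ge1$, this and Lemma~\ref{lem:cut} yield
\begin{align*}
    Z(a_0,b_0)^{4^k}\le Z(2^ka_0,2^kb_0)\le Z(a,b)^{\lfloor2^ka_0/(a+1)\rfloor\,\lfloor2^kb_0/(b+1)\rfloor}\,.
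\end{align*}
Raise this to the power $1/(4^ka_0b_0)$, let $k\to\infty$, and take the supremum over $a_0,b_0$.
\end{proof}

\subsection{Transfer operators}\label{ssec:transfer}

Let $x=(x_i)$ be the configuration in one column, and let $q(x)$ be the product of $\rho$ over the vertical edges of that column. The transfer operator acts on $L^2(q(x)\,\D x)$ by
\begin{align*}
    Tf(x)\deq\int\prod_i\rho(x_i,y_i)\,f(y)\,q(y)\,\D y\,.
\end{align*}
Its kernel is symmetric and non-negative, and $T1\le1$. Hence $T$ is a self-adjoint contraction by Schur's test. We will bound the norms of such operators by partition functions of long strips.

\begin{lemma}[Growth principle]\label{lem:growth}
Let $M$ be a bounded self-adjoint operator on $L^2(q(x)\,\D x)$. If $\limsup_k\abs{\langle f,M^kf\rangle}^{1/k}\le\theta$ for every bounded $f$ with bounded support, then $\norm M\le\theta$.
\end{lemma}
\begin{proof}
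Taking $k$ even shows that the spectral measure of each such $f$ is supported in $[-\theta,\theta]$. These functions are dense.
\end{proof}

\subsection{The star weight}\label{ssec:star}

Integrating out a vertex whose neighbors have the values $x\in\cX^4$ produces the \emph{star weight}
\begin{align*}
    W(x)\deq\int\prod_{i=1}^4\rho(x_i,y)\,\D y\in[0,1]\,.
\end{align*}
It is unchanged when the same isometry is applied to all four arguments.

\begin{lemma}\label{lem:cont}
The function $W$ is uniformly continuous, and $W(o,o,o,o)>0$.
\end{lemma}
\begin{proof}
We have $\abs{W(x)-W(x')}\le\sum_i\norm{\rho(x_i,\cdot)-\rho(x_i',\cdot)}_{L^1}$. The $i$-th term depends only on $\dist(x_i,x_i')$. It tends to zero with that distance, because translations and rotations act continuously on $L^1$. Finally, $W(o,o,o,o)=\int\rho(o,y)^4\,\D y>0$.
\end{proof}

Let $\cO$ be the set of unpinned odd vertices. For $u\in\cO$, we write $W_u$ for $W$ evaluated at the four neighbors of $u$, and similarly for other functions on $\cX^4$. Almost surely, $W_u>0$.

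\section{Reflection arguments}\label{sec:reflect}

The goal of this section is Proposition~\ref{prop:negative}, a bound on negative moments of the star weights. It is the only input from the global geometry that we use later.

\subsection{The cost of the boundary condition}\label{ssec:boundary}

We first show that in both geometries the free energy is that of a free square, up to a term of the order of the perimeter.

\begin{prop}\label{prop:lower}
On the torus and in the box, $\cZ\ge e^{-Cn}\,\lambda^{4(n-1)^2}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:cont}, we can fix $\delta,w_0>0$ such that $W\ge w_0$ on $(B')^4$, where $B'\deq B(o,2\delta)$. Let $B\deq B(o,\delta)$. For $\kappa>0$, define
\begin{align*}
    E\deq\Bigl\{(s,s'):\int_{B(s,\delta)}\rho(x,s')\,\D x\ge\kappa\Bigr\}\,,\qquad
    D\deq\Bigl\{s':\int_{B'}\rho(x,s')\,\D x\ge\kappa\Bigr\}\,.
\end{align*}
Membership in $E$ depends only on $\dist(s,s')$, so $E$ is symmetric. This distance is bounded on $E$ because $\rho$ is integrable. The integral defining $E$ equals $\int_{B(s',\delta)}\rho(s,x)\,\D x$, which is positive for every $s'$ in the support of the measure $\rho(s,x)\,\D x$. We can therefore fix $\kappa$ so small that
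\begin{align}\label{eq:kappa}
    \int\rho(s,s')\,\one_{E^c}(s,s')\,\D s'\le\lambda^2/2\,.
\end{align}
Note that $s\in B$ and $(s,s')\in E$ imply $s'\in D$.

Call a vertex \emph{flat} if it is even with value in $B$, or odd with value in $D$. Let $b\deq2n-6$ and $Q\deq\{0,\dots,b\}^2$. We flatten one side of $Q$, then all four sides, and then attach $Q$ to the rest of the graph.

\emph{Step 1: one side.} Let $T$ be the transfer operator for a free column $(x_0,\dots,x_b)$. If $f_L$ is the indicator of $\{x_0\in B(o,L)\}$, then $\langle f_L,T^af_L\rangle/\norm{f_L}^2\to Z(a,b)$ as $L\to\infty$. This is immediate on the sphere, and on $\R$ it follows by dominated convergence. Thus $\norm T^a\ge Z(a,b)$. Letting $a\to\infty$ in Lemma~\ref{lem:free} gives $\norm T\ge\lambda^{b+1}$.

Write $T=T'+T''$ by multiplying the kernel by $\one_E(x_0,y_0)$ and by $\one_{E^c}(x_0,y_0)$, respectively. For bounded $f$ with bounded support, we cut off the bottom row and use~\eqref{eq:kappa} to get
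\begin{align*}
    \abs{\langle f,(T'')^kf\rangle}\le C_f\,(\lambda^2/2)^k\,Z(k,b-1)\le C_f\,(\lambda^{b+1}/2)^k\,.
\end{align*}
By Lemma~\ref{lem:growth}, $\norm{T''}\le\lambda^{b+1}/2$, and so $\norm{T'}\ge\lambda^{b+1}/2$.

For $A\subseteq\cX$, let $P_A$ be multiplication by $\one_A(x_0)$. Partition $\cX$ into Borel cells $A_i$ of diameter at most $\delta$, using intervals of length $\delta$ on $\R$ and finitely many cells on the sphere. Each cell is related by $E$ to at most $\Delta$ cells, where $\Delta$ does not depend on $b$. Then
\begin{align*}
    \norm{T'}\le\Delta\sup_{i,j}\norm{P_{A_i}T'P_{A_j}}\le\Delta\,\norm{P_BT'}\le\Delta\,\norm{P_BTP_D}\,.
\end{align*}
The first inequality is Schur's test for block operators. The second holds because $T'$ commutes with isometries and every cell lies in an isometric copy of $B$. The third is a pointwise comparison of non-negative kernels. Hence $M\deq P_BTP_DTP_B$ satisfies $\norm M\ge(\lambda^{b+1}/(2\Delta))^2$.

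For even $a$, let $Y(a)$ be the unpinned measure $\nu$ of the event that the bottom row of the $a\times b$ rectangle is flat. Then $\abs{\langle f,M^kf\rangle}\le\norm f_\infty^2\,Y(2k)$. For large $k$, the $2k\times b$ rectangle contains $\lfloor2k/(b+2)\rfloor$ disjoint translates of $Q$ by multiples of the even number $b+2$. At each remaining vertex, drop the flatness constraint and keep only the edge to its left neighbor. This shows that $Y(2k)\le Y(b)^{\lfloor2k/(b+2)\rfloor}$. Lemma~\ref{lem:growth} now gives
\begin{align*}
    Y(b)\ge\norm M^{(b+2)/2}\ge e^{-Cb}\,\lambda^{b^2}\,.
\end{align*}

\emph{Step 2: four sides.} Let $\vartheta$ be the reflection in a diagonal of $Q$. It preserves parity because $b$ is even. Suppose that an event $F$ depends on one closed half of $Q$, and implies $\varphi_x\in B$ for a fixed vertex $x$ on that diagonal. The restriction of $\nu_Q$ to $\{\varphi_x\in B\}$ has mass $\abs B\,Z(b,b)$. Given the values on the diagonal, the two halves are independent, and their laws are mirror images of each other. Jensen's inequality gives
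\begin{align*}
    \nu_Q(F\cap\vartheta F)\ge\frac{\nu_Q(F)^2}{\abs B\,Z(b,b)}\,.
\end{align*}
Apply this to the flat bottom side with $x=(0,0)$. Then apply it to the flat bottom and left sides, with $x=(b,0)$ and the other diagonal. Since $Z(b,b)\le\lambda^{b^2}$, we obtain
\begin{align}\label{eq:flat}
    \nu_Q\{\text{all four sides are flat}\}\ge\frac{Y(b)^4}{(\abs B\,Z(b,b))^3}\ge e^{-Cb}\,\lambda^{b^2}\,.
\end{align}

\emph{Step 3: gluing.} Identify $Q$ with $\Lambda_{n-3}$ by a translation, which preserves parity. Restrict to configurations in which its four sides are flat and every unpinned even vertex outside it has its value in $B'$. There are $O(n)$ vertices outside $Q$. Integrating out an unpinned odd one gives a factor of at least $w_0$. After this, an unpinned even vertex outside $Q$ has either one edge to a flat odd vertex of $Q$, or one or two edges to pinned vertices, or no edges. Its integral is at least
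\begin{align*}
    \kappa\,,\qquad \int_{B'}\rho(o,x)^2\,\D x\,,\qquad\text{or}\qquad\abs{B'}\,,
\end{align*}
respectively. In the box, the second quantity is positive by~\eqref{eq:box}. On the torus we carry out this integration with no vertex pinned, so the second case does not occur. The result is then at most $\abs B\,\cZ$, because a corner of $Q$ has its value in $B$. In both cases the claim follows from~\eqref{eq:flat} and $b\le2\,(n-1)$.
\end{proof}

\subsection{Negative moments of the star weights}\label{ssec:negative}

Proposition~\ref{prop:lower} has an error $e^{Cn}$, which is too large to use at scales $r\ll n$. Log-convexity shows that a central strip of width $r$ pays only its proportional share of this error.

\begin{prop}\label{prop:negative}
There is $K\ge1$, depending only on $U$ and $\cX$, with the following property. Let $1\le r\le n/2$ be an integer, and let $A\subseteq\cO$ consist of vertices whose first coordinate lies in $[-r,r]$. Then
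\begin{align*}
    \E\prod_{u\in A}W_u^{-1/2}\le K^{\abs A+r}\,.
\end{align*}
\end{prop}
\begin{proof}
Split $A$ according to the parity of the first coordinate. By the Cauchy--Schwarz inequality, it suffices to prove $\E\prod_{u\in A}W_u^{-1}\le C^{\abs A+r}$ when all first coordinates in $A$ have the same parity. Integrating out the vertices of $A$, no two of which are adjacent, gives
\begin{align}\label{eq:delete}
    \E\prod_{u\in A}W_u^{-1}\le\frac{\cZ(A)}{\cZ}\,,
\end{align}
where $\cZ(A)$ is the partition function with these vertices and their edges deleted.

Let $T$ be the transfer operator for a column of our graph. On the torus, the column is a cycle of $2n$ vertices. In the box it has $2n-1$ unpinned vertices, and $q$ includes the two edges to the boundary. For a set $J$ of pairwise non-adjacent rows, let $T_J$ be the two-step transfer operator in which the vertices of the middle column in the rows $J$ are deleted. Thus $T_\varnothing=T^2$. The kernel of $T_J$ is symmetric and non-negative, and keeping only a spanning forest shows that $T_J1\le1$. So $T_J$ is a self-adjoint contraction. We claim that
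\begin{align}\label{eq:opnorm}
    \norm{T_J}\le\lambda^{2\,(2n-2-2\abs J)}\,,\qquad\text{and in particular}\qquad\norm T\le\lambda^{2n-2}\,.
\end{align}
Indeed, let $f$ be bounded with bounded support. After dropping any edges to pinned vertices, $\abs{\langle f,T_J^kf\rangle}$ is at most $C_f$ times the partition function of a connected graph with $2k+1$ columns. Take $2n-1$ consecutive rows and remove those in $J$. This leaves at most $\abs J+1$ rectangles of width $2k$, whose heights sum to at least $2n-2-2\abs J$. Lemmas~\ref{lem:cut}, \ref{lem:free} and~\ref{lem:growth} give~\eqref{eq:opnorm}.

Put $L\deq n-1$ and $w\deq r+1\le L$. Let $\omega$ be the configuration in the columns $\pm n$, and let $h_\omega(x)\deq\prod_i\rho(\omega_i,x_i)$. In the box, let $\alpha$ be the point mass at $\omega=(o,\dots,o)$. On the torus the two columns coincide. We move the pin to that column, which changes neither $\cZ$ nor $\cZ(A)$, and let $\alpha$ be $q(\omega)\,\D\omega$ with that coordinate pinned. Define
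\begin{align*}
    z(k)\deq\int\norm{T^kh_\omega}^2\,\alpha(\D\omega)\,.
\end{align*}
Then $z(0)\le1$ and $z(L)=\cZ$. By the spectral theorem, $z(k)$ is the $2k$-th moment of a positive measure. H\"older's inequality therefore gives $z(L-w)\le\cZ^{1-w/L}$.

With $A$ deleted, the $2w$ steps from column $-w$ to column $w$ are described by a product $M$ of operators $T$ and $T_J$. By~\eqref{eq:opnorm}, $\norm M\le\lambda^{4Lw-4\abs A}$. Hence
\begin{align*}
    \frac{\cZ(A)}{\cZ}=\frac1\cZ\int\langle T^{L-w}h_\omega,\,M\,T^{L-w}h_\omega\rangle\,\alpha(\D\omega)
    \le\lambda^{4Lw-4\abs A}\,\cZ^{-w/L}\le\lambda^{-4\abs A}\,e^{Cnw/L}\,,
\end{align*}
where the last step is Proposition~\ref{prop:lower}. Since $nw/L\le4r$, this and~\eqref{eq:delete} finish the proof.
\end{proof}

\section{Shifting arguments}\label{sec:shift}

To prepare for the bound on the maximum, we allow the center of the shift to move. In this section, $v$ is any even vertex with first coordinate $0$, and $R$ is any sufficiently large integer that is at most the $\ell^\infty$ distance from $v$ to $\pin$. In particular, $R\le n$. We fix $\eta\in(0,1)$ and put $\gamma\deq1+\eta/8$.

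\subsection{Soft and rigid vertices}\label{ssec:marks}

For $\mathbf t\in\R^4$ and $x\in\cX^4$, write $g_{\mathbf t}x\deq(g_{t_i}x_i)_{i\le4}$ and $\osc\mathbf t\deq\max_it_i-\min_it_i$. Let $\varepsilon\in(0,1/4)$ be a constant depending only on $K$, to be chosen in Lemma~\ref{lem:profile}. By Lemma~\ref{lem:cont}, there is a smooth compactly supported probability density $\xi$ on $\R^4$ such that
\begin{align*}
    \widetilde W(x)\deq\int W(g_{\mathbf t}x)\,\xi(\mathbf t)\,\D\mathbf t\qquad\text{satisfies}\qquad\abs{\widetilde W-W}\le\varepsilon\,.
\end{align*}
The map $\mathbf t\mapsto\widetilde W(g_{\mathbf t}x)$ is smooth, and each of its derivatives is bounded uniformly in $x$. It is unchanged when a constant is added to all coordinates of $\mathbf t$.

Choose a smooth $\chi:\R\to[0,1]$ that vanishes exactly on $(-\infty,2\varepsilon]$, equals $1$ on $[3\varepsilon,\infty)$, and equals $\exp(-(s-2\varepsilon)^{-2/(\gamma-1)})$ for $s$ slightly larger than $2\varepsilon$. Set
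\begin{align*}
    \psi(s)\deq(s-\varepsilon)\,\chi(s)\,,\qquad G\deq\psi(\widetilde W)\,.
\end{align*}

\begin{lemma}[Smooth minorant]\label{lem:minorant}
We have $0\le G\le W\le G+4\varepsilon$. If $G(x)>0$, then for $\mathbf t\in\R^4$ and $j\in\{1,2\}$,
\begin{align*}
    \Bigl\lvert\frac{\D^j}{\D s^j}\Big|_{s=0}\log G(g_{s\mathbf t}x)\Bigr\rvert\le C\,(\osc\mathbf t)^j\,\Bigl(1+\log\frac1{G(x)}\Bigr)^\gamma\,.
\end{align*}
\end{lemma}
\begin{proof}
Where $G>0$, we have $G\le\widetilde W-\varepsilon\le W$. If $\widetilde W\ge3\varepsilon$ then $W-G\le2\varepsilon$, and otherwise $W\le4\varepsilon$. On $(2\varepsilon,1]$,
\begin{align*}
    \abs{(\log\psi)'}+\abs{(\log\psi)''}\le C\,(1+\log(1/\psi))^\gamma\,.
\end{align*}
Near $2\varepsilon$ this follows from the formula for $\chi$, because $a\deq2/(\gamma-1)$ satisfies $a+2=\gamma a$. Elsewhere it follows by compactness. Now subtract $\min_it_i$ from all coordinates of $\mathbf t$ and apply the chain rule.
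\end{proof}

We enlarge the probability space with marks. Given $\varphi$, each $u\in\cO$ is independently declared \emph{soft} with probability $G_u/W_u$, and \emph{rigid} otherwise. The joint density of the marks $\sigma$ and the values at the unpinned even vertices is
\begin{align}\label{eq:joint}
    F_\sigma(\varphi)=\frac{F_{\pin}(\varphi)}{\cZ}\prod_{u\text{ soft}}G_u\prod_{u\text{ rigid}}(W_u-G_u)\,,
\end{align}
where $F_{\pin}$ collects the weights of the edges at pinned odd vertices. Let $\ell_u\deq\log(1/G_u)$ if $u$ is soft, and $\ell_u\deq0$ otherwise. By Lemma~\ref{lem:minorant},
\begin{align*}
    \Pb\{u\text{ rigid}\mid\varphi\}\le\min\{1,4\varepsilon/W_u\}\le2\sqrt\varepsilon\,W_u^{-1/2}\,,\qquad
    \E[e^{\ell_u/2}\mid\varphi]\le1+\frac{G_u^{1/2}}{W_u}\le2\,W_u^{-1/2}\,.
\end{align*}
Suppose that $4r\le R$ and that $A\subseteq\cO$ lies within $\ell^\infty$ distance $2r$ of $v$. Conditional independence and Proposition~\ref{prop:negative} give
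\begin{align}\label{eq:marks}
    \Pb\{\text{all of }A\text{ is rigid}\}\le K^{2r}\,(2K\sqrt\varepsilon)^{\abs A}\,,\qquad
    \E\prod_{u\in A}e^{\ell_u/2}\le K^{2r}\,(2K)^{\abs A}\,.
\end{align}

\subsection{One scale}\label{ssec:onescale}

Let $r$ be an integer with $4\le r\le R/4$, and let $\cA_r\deq\{u\in\cO:r\le\norm{u-v}_\infty\le2r\}$. For a function $\tau$ on the even vertices, let $\osc_u\tau$ be its oscillation over the four neighbors of $u$. We construct a unit shift across $\cA_r$ that leaves every rigid factor in~\eqref{eq:joint} unchanged.

\begin{lemma}[One-scale shift]\label{lem:profile}
If $\varepsilon$ is small enough in terms of $K$, there is an event $\cG_r$, determined by the marks, with $\Pb(\cG_r)\ge1-e^{-2r}$ and the following property. On $\cG_r$, the marks determine a function $\tau_r$ on the even vertices such that:
\begin{enumerate}
    \item $\tau_r(x)=1$ if $\norm{x-v}_\infty\le r$, and $\tau_r(x)=0$ if $\norm{x-v}_\infty\ge2r$;
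    \item $\osc_u\tau_r\le8/r$ for soft $u\in\cA_r$, and $\osc_u\tau_r=0$ for every other $u\in\cO$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d(x)$ be the least number of soft vertices on a path from $\{y:\norm{y-v}_\infty\le r\}$ to $x$. Let $\cG_r$ be the event that $d(x)\ge r/8$ whenever $\norm{x-v}_\infty\ge2r$, and put $\tau_r\deq(1-8d/r)_+$. The first property is immediate, and it implies $\osc_u\tau_r=0$ for $u\notin\cA_r$. If $x,x'$ are neighbors of $u$, then $\abs{d(x)-d(x')}\le\one\{u\text{ soft}\}$. This gives the second property.

If $\cG_r$ fails, some self-avoiding path crosses the annulus and has fewer than $r/8$ soft vertices. Consider its first $r$ vertices after its last visit to the inner box. They lie within distance $2r$ of $v$, and at least $\lfloor r/2\rfloor-r/8\ge r/4$ of them are rigid. There are at most $8r\cdot4^r$ choices for this segment and at most $2^r$ choices for its rigid subset. By~\eqref{eq:marks}, for small enough $\varepsilon$,
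\begin{align*}
    \Pb(\cG_r^c)\le8r\cdot8^r\,K^{2r}\,(2K\sqrt\varepsilon)^{r/4}\le e^{-2r}\qquad\text{for all }r\ge4\,.&\qedhere
\end{align*}
\end{proof}

By Lemma~\ref{lem:minorant}, the second derivative of $\log F_\sigma$ in the direction $\tau_r$ is at most
\begin{align*}
    H_r\deq\frac{C_0}{r^2}\sum_{u\in\cA_r}(1+\ell_u)^\gamma
\end{align*}
in absolute value, for a suitable constant $C_0$. This is where the dimension enters: the sum has $O(r^2)$ terms, so the curvature is of order one at every scale.

\begin{lemma}[One-scale curvature bound]\label{lem:curv}
For $1\le k\le\lfloor r^{2/\gamma}\rfloor$, we have $(\E H_r^k)^{1/k}\le C$.
\end{lemma}

The proof is a moment computation based on~\eqref{eq:marks}, and is deferred to \S\ref{app:moments}.

\subsection{Composition over scales}\label{ssec:compose}

We use the scales
\begin{align*}
    r_j\deq4^{j-1}\,\lceil R^{1-\eta/8}\rceil\,,\qquad1\le j\le m\deq\lfloor\log_4(R/r_1)\rfloor\,.
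\end{align*}
They satisfy $4r_j\le R$, and the annuli $\cA_{r_j}$ are disjoint. Put $\cG\deq\bigcap_j\cG_{r_j}$ and $k_\star\deq\lfloor r_1^{2/\gamma}\rfloor$. Since $r_1^{2/\gamma}\ge R^{2-\eta/2}$, for large $R$ we have
\begin{align}\label{eq:params}
    m\ge c\log R\,,\qquad\Pb(\cG)\ge1-e^{-\sqrt R}\,,\qquad k_\star\ge R^{2-\eta}+3\,.
\end{align}
Write $\E_\cG Y\deq\E[Y\one_\cG]$ and $\norm Y_k\deq(\E_\cG\abs Y^k)^{1/k}$. This norm is non-decreasing in $k$.

For a non-empty $I\subseteq\{1,\dots,m\}$, we divide a unit shift equally among the scales in $I$:
\begin{align*}
    \tau_I\deq\frac1{\abs I}\sum_{j\in I}\tau_{r_j}\,,\qquad H_I\deq\frac1{\abs I^2}\sum_{j\in I}H_{r_j}\,.
\end{align*}
On $\cG$, define the flow $\Phi^I_t$ that fixes the marks and sends $\varphi_x$ to $g_{t\tau_I(x)}\varphi_x$ at each even vertex $x$. It preserves the product reference measure and the event $\cG$. It acts as $g_t$ at $v$, and it fixes every vertex at distance at least $R/2$ from $v$. In~\eqref{eq:joint}, only the soft factors in the annuli indexed by $I$ vary along this flow. Let $\partial_I$ denote the derivative along it. On $\{F_\sigma>0\}$, define the \emph{score}
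\begin{align*}
    S_I\deq\partial_I\log F_\sigma=\sum_{j\in I}\ \sum_{u\in\cA_{r_j}\text{ soft}}\partial_I\log G_u\,.
\end{align*}
For $j\in I$ and $u\in\cA_{r_j}$, we have $\osc_u\tau_I\le8/(\abs I\,r_j)$. Lemmas~\ref{lem:minorant} and~\ref{lem:curv} therefore give a constant $C_1$ such that
\begin{align}\label{eq:curvI}
    \abs{\partial_IS_I}\le H_I\,,\qquad\norm{H_I}_k\le\frac{C_1}{\abs I}\quad\text{for }1\le k\le k_\star\,.
\end{align}

Because $G$ vanishes to infinite order, the hard constraints produce no boundary terms when we integrate by parts.

\begin{lemma}[Integration by parts]\label{lem:ibp}
Let $Y=Y_0\,Y_1\,S_I^j$, where $j\ge0$ is an integer and $Y_0,Y_1$ are functions of the marks and the even values. Suppose that $Y_0$ is invariant under $\Phi^I$ and has finite moments of all orders. Suppose that $Y_1$ is bounded and continuously differentiable along $\Phi^I$, with bounded derivative. Then
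\begin{align*}
    \E_\cG[S_IY]=-\E_\cG[\partial_IY]\,.
\end{align*}
\end{lemma}
\begin{proof}
Fix marks $\sigma$ in $\cG$, and let $\Psi\deq F_\sigma Y$, extended by zero where $F_\sigma=0$. For each $i\ge0$, the function $\psi\cdot((\log\psi)')^i$, extended by zero, is smooth and has zero derivative on $\{\psi=0\}$. Expanding $S_I^j$ thus shows that $\Psi$ is continuously differentiable along the flow. Its derivative is $F_\sigma\,(S_IY+\partial_IY)$ where $F_\sigma>0$, and zero elsewhere. Both $\Psi$ and $\partial_I\Psi$ are integrable, by Lemma~\ref{lem:minorant} and~\eqref{eq:marks}. Now integrate the identity
\begin{align*}
    \Psi\circ\Phi^I_1-\Psi=\int_0^1(\partial_I\Psi)\circ\Phi^I_t\,\D t
\end{align*}
against the invariant reference measure. This gives $\int\partial_I\Psi=0$, and we sum over $\sigma$.
\end{proof}

\begin{theorem}[Sub-Gaussian moments of the score]\label{thm:score}
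Let $S\deq S_{\{1,\dots,m\}}$ and $\beta\deq2C_1/m\le C/\log R$. Then
\begin{align*}
    \norm S_k\le\sqrt{\beta k}\qquad\text{for all real }k\in[2,k_\star]\,.
\end{align*}
\end{theorem}
\begin{proof}
Let $I=\{1,\dots,m\}$ and $j\deq\lceil k/2\rceil\le k$. By Lemma~\ref{lem:ibp},~\eqref{eq:curvI} and H\"older's inequality,
\begin{align*}
    \norm S_{2j}^{2j}=-(2j-1)\,\E_\cG[S^{2j-2}\,\partial_IS]\le(2j-1)\,\norm S_{2j}^{2j-2}\,\norm{H_I}_j\,.
\end{align*}
All these moments are finite, so $\norm S_k^2\le\norm S_{2j}^2\le2k\,C_1/m$.
\end{proof}

\section{Shift Harnack inequalities and delocalization}\label{sec:harnack}

We integrate the score estimate in \S\ref{ssec:harnack}, and draw the consequences for surfaces in \S\ref{ssec:surfaces}. In both of these subsections, $\cX=\R$. Spin systems are treated in \S\ref{ssec:spins}.

\subsection{From the score to the shift Harnack inequality}\label{ssec:harnack}

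The following argument is a version, with finitely many moments, of the passage from gradient--entropy bounds to shift Harnack inequalities in~\cite{Wan14,AC24}.

\harnackthm*

\begin{proof}
We prove a slightly more general statement. Let $v$ and $R$ be as in \S\ref{sec:shift}, and let $X$ be the vector of heights at the even vertices at distance at least $R$ from $v$. For a Borel function $f$ with values in $[0,1]$, put $h(t)\deq\E_\cG f(\varphi_v+t,X)$. Let $\theta\deq\exp(-R^{2-\eta})$. We claim that
\begin{align}\label{eq:general}
    h(t)^p\le\exp\Bigl(3\,(p-1)+\frac{2\beta p\,t^2}{p-1}\Bigr)\,\{h(0)+\theta\}\,.
\end{align}
The theorem is the case $v=0$, with $\mu\deq\Pb(\{\varphi_0\in\cdot\}\cap\cG)$.

The conditional law of $\varphi_v$ given $X$ has a density. By mollification and dominated convergence, we may therefore assume that $f$ is smooth in its first argument, with bounded derivative. The flow moves $\varphi_v$ at unit speed and fixes $X$. Lemma~\ref{lem:ibp}, H\"older's inequality and Theorem~\ref{thm:score} give, for every $k\in[2,k_\star]$,
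\begin{align*}
    \abs{h'(t)}=\abs{\E_\cG[S\,f(\varphi_v+t,X)]}\le\sqrt{\beta k}\;h(t)^{1-1/k}\,.
\end{align*}
We choose $k=k(t)\deq3-\log(h(t)+\theta)$, which lies in $[2,k_\star]$ by~\eqref{eq:params}. Since $(h(t)+\theta)^{-1/k(t)}\le e$, we obtain $\abs{k'}\le e\sqrt{\beta k}$. Thus $\sqrt{k(0)}\le\sqrt{k(t)}+e\sqrt\beta\,\abs t/2$. By Young's inequality and $e^2/4\le2$,
\begin{align*}
    k(0)\le p\,k(t)+\frac{2\beta p\,t^2}{p-1}\,.
\end{align*}
Exponentiating gives~\eqref{eq:general}.
\end{proof}

\subsection{Implications for random surfaces}\label{ssec:surfaces}

\delocthm*

\begin{proof}
$(\mathsf{SmallBall})$. Take $v=0$. Choose a smooth $f$ with bounded derivative such that $f'\ge\one_J$ and $0\le f\le2\abs J$. By Lemma~\ref{lem:ibp} and Theorem~\ref{thm:score},
\begin{align*}
    \Pb\{\varphi_0\in J\}\le\E_\cG f'(\varphi_0)+\Pb(\cG^c)\le2\abs J\,\norm S_2+e^{-\sqrt R}\le\frac{C\,\abs J}{\sqrt{\log R}}\,.
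\end{align*}
The last step uses $\abs J\ge1/R$.

$(\mathsf{Var})$. By $(\mathsf{SmallBall})$, every interval of length $c\sqrt{\log R}$ has probability at most $1/2$. If the variance is finite, apply this to the interval centered at the mean.

$(\mathsf{Tail})$. The law of $\varphi_0$ is symmetric, so the measure in Theorem~\ref{thm:harnack} satisfies $\mu([0,\infty))\ge1/4$. Apply that theorem with $p=2$, the shift $s\deq t\sqrt{\log R}$, and $f=\one_{[s,\infty)}$. This yields
\begin{align*}
    \Pb\{\varphi_0\ge s\}\ge\frac1{16}\exp(-3-Ct^2)-\exp(-R^{2-\eta})\,.
\end{align*}
For $t^2\le R^{2-2\eta}$ and large $R$, the second term is at most half of the first.

$(\mathsf{Max})$. We use~\eqref{eq:general} with $R'\deq\lfloor\sqrt n\rfloor$ in place of $R$. Among the even vertices $(0,2iR')$ with $0\le i\le n/(4R')$, keep those at distance at least $R'$ from $\pin$. For large $n$ this leaves vertices $v_1,\dots,v_L$ with $L\ge n^{1/3}$. For $a>0$, consider the events
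\begin{align*}
    E_0\deq\{\abs{\varphi_{v_j}}\le a\text{ for all }j\}\,,\qquad
    E_i\deq\{\varphi_{v_i}\in[2a,4a]\text{ and }\abs{\varphi_{v_j}}\le a\text{ for all }j\ne i\}\,.
\end{align*}
They are disjoint, so $\Pb(E_i)\le n^{-1/3}$ for some $i\ge1$. Adding $3a$ to $\varphi_{v_i}$ maps $E_0$ onto $E_i$. Hence~\eqref{eq:general}, with $v=v_i$, $p=2$ and $t=3a$, gives
\begin{align*}
    \bigl(\Pb(E_0)-e^{-\sqrt{R'}}\bigr)_+^2\le\exp\Bigl(3+\frac{Ca^2}{\log n}\Bigr)\,\bigl(n^{-1/3}+e^{-R'}\bigr)\,.
\end{align*}
Take $a=c\log n$ with $Cc^2\le1/6$. Then $\Pb(E_0)\le Cn^{-1/12}$, which proves the claim.
\end{proof}

\subsection{Implications for spin systems}\label{ssec:spins}

A single integration by parts would bound the correlation by $C/\sqrt{\log R}$. To obtain a power law, we group the scales into blocks and integrate by parts once in each block.

\spinthm*

\begin{proof}
Take $v=0$ and $\eta=1/2$. Choose disjoint sets $I_1,\dots,I_L\subseteq\{1,\dots,m\}$ of size $\lceil4C_1\rceil$, with $c\log R\le L\le k_\star$. Abbreviate $S_l\deq S_{I_l}$ and $H^{(l)}\deq H_{I_l}$. For $l\ne l'$, the function $\tau_{I_l}$ is constant on the neighbors of each vertex in the annuli indexed by $I_{l'}$. Hence $S_{l'}$ and $H^{(l')}$ are invariant under $\Phi^{I_l}$.

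Let $\zeta\deq\langle\varphi_0,e_1\rangle+\mathrm i\,\langle\varphi_0,e_2\rangle$, so that $\abs\zeta\le1$ and $\partial_{I_l}\zeta=\mathrm i\zeta$. Applying Lemma~\ref{lem:ibp} once for each block gives
\begin{align*}
    \E_\cG[\zeta\,S_1\cdots S_L]=(-\mathrm i)^L\,\E_\cG\zeta\,.
\end{align*}
The same lemma and~\eqref{eq:curvI} give $\E_\cG[S_l^2\,Y_0]\le\E_\cG[H^{(l)}\,Y_0]$ whenever $Y_0\ge0$ is invariant under $\Phi^{I_l}$ and has all moments. We can thus replace each $S_l^2$ by $H^{(l)}$ in turn. By the Cauchy--Schwarz and H\"older inequalities,
\begin{align*}
    \abs{\E_\cG\zeta}^2\le\E_\cG\prod_{l=1}^LS_l^2\le\E_\cG\prod_{l=1}^LH^{(l)}\le\prod_{l=1}^L\norm{H^{(l)}}_L\le4^{-L}\,.
\end{align*}
Therefore $\abs{\E\langle\varphi_0,e_1\rangle}\le2^{-L}+e^{-\sqrt R}\le R^{-c}$.
\end{proof}

We end by noting what is not proved here. Our results bound fluctuations from below, and say nothing about matching upper bounds or a Gaussian scaling limit. In the box, the reflection argument requires the observed vertex to lie on an axis of symmetry. Since \S\ref{sec:shift} uses the boundary condition only through Proposition~\ref{prop:negative}, extending that estimate is a route to other vertices and domains. Arbitrary boundary values cannot be allowed: values of nearly maximal slope confine the hammock surface to an arbitrarily thin slab.

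\appendix

\section{Deferred details}\label{sec:app}

\subsection{Tightness}\label{app:tight}

\paragraph*{The orders of magnitude.}
For quadratic $U$, the height $\varphi_0$ is a centered Gaussian variable. Its variance is proportional to the effective resistance between $0$ and $\pin$, which is of order $\log R$. This matches $(\mathsf{Var})$, $(\mathsf{SmallBall})$, $(\mathsf{Tail})$, and the term $t^2/\log R$ in Theorem~\ref{thm:harnack}, up to constants. All heights have variance $O(\log n)$, so a union bound gives $\max_x\abs{\varphi_x}\le C\log n$ with probability tending to one. This matches the order $\log n$ in $(\mathsf{Max})$.

\paragraph*{The range of shifts.}
For the hammock potential, $\abs{\varphi_0}\le2R$ almost surely. Hence $(\mathsf{Tail})$ fails for $t>2R/\sqrt{\log R}$. Next, take $p=2$, $t=5R$ and $f=\one_{(2R,\infty)}$ in Theorem~\ref{thm:harnack}. The left side is at least $1/4$, while $\mu(f)=0$. So an additive error of at least $\exp(-CR^2/\log R)$ is necessary, and the exponent $2-\eta$ cannot be replaced by $2$.

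\subsection{Moments of the curvature}\label{app:moments}

\begin{proof}[Proof of Lemma~\ref{lem:curv}]
It suffices to take $k=\lfloor r^{2/\gamma}\rfloor$, so that $k\ge r$ and $k^\gamma\le r^2$. Let $\Sigma\deq\sum_{u\in\cA_r}(1+\ell_u)^\gamma$, and expand $\Sigma^k$ by the multinomial theorem. Consider a term that involves $j$ distinct vertices, with multiplicities $k_1,\dots,k_j\ge1$.

We have $(1+\ell)^{\gamma k_i}\le C^{k_i}\,k_i^{\gamma k_i}\,e^{\ell/2}$ for all $\ell\ge0$. By~\eqref{eq:marks} and $r\le k$, the expectation of this term, including its multinomial coefficient, is at most
\begin{align*}
    C^k\,\frac{k!}{\prod_ik_i!}\prod_ik_i^{\gamma k_i}\le C^k\,k!\,\Bigl(\prod_ik_i^{k_i}\Bigr)^{\gamma-1}\le C^k\,k!\;k^{(\gamma-1)(k-j)}\,.
\end{align*}
Here we used $k_i!\ge(k_i/e)^{k_i}$ and then $\prod_ik_i^{k_i}\le k^{k-j}\prod_ik_i\le2^k\,k^{k-j}$.

Since $\abs{\cA_r}\le25r^2$, there are at most $2^k\,(25r^2)^j/j!$ terms with $j$ distinct vertices. Also $k!/j!\le k^{k-j}$. Therefore
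\begin{align*}
    \E\Sigma^k\le C^k\sum_{j=1}^kr^{2j}\,k^{\gamma(k-j)}\le k\,C^k\,r^{2k}\,.
\end{align*}
Taking $k$-th roots and recalling that $H_r=C_0\,\Sigma/r^2$ proves the lemma.
\end{proof}

\end{document}
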